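\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm{e}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EU}{\mathrm{E}_U}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Large deviations of the KMP model]{Dynamical large deviations of the Kipnis--Marchioro--Presutti model in dimension two and higher}
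\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the full dynamical large deviation principle for the Kipnis--Marchioro--Presutti model of heat conduction, started in equilibrium on the torus, in every dimension $d\ge2$ and for every value of the $su(1,1)$ index. The rate function is explicit. It agrees with macroscopic fluctuation theory near equilibrium, but not in general: energy can be withdrawn into a condensate, at a cost equal to the loss of entropy, and released elsewhere for free. For $d\ge 3$ the rate function is convex. For $d=2$ it contains an additional lattice term, proportional to the time during which a condensate exists. Both bounds come from the M\"obius covariance of the dual process.

\medskip
\noindent\emph{MSC2020:} 60F10; 60K35; 82C22

\medskip
\noindent\emph{Keywords:} KMP model; large deviations; macroscopic fluctuation theory; $su(1,1)$ symmetry; duality; condensation
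\end{abstract}

\section{Introduction}

Several stochastic models of heat conduction share a hidden $su(1,1)$ symmetry \cite{GKRV}. The symmetry produces dualities, and the dualities give access to moments, to correlations and to Fourier's law. With such applications to transport as their motivation, Floreani, Jansen and Wagner \cite{FJW} constructed representations of the $su(1,1)$ current algebra and described the action of the group on exponential vectors by M\"obius transformations. Here we use this action to solve a transport problem that is out of reach of any fixed number of moments.

The basic example is the model of Kipnis, Marchioro and Presutti (KMP) \cite{KMP}. Every site of a lattice carries an energy. At random times two neighbors pool their energies and split the sum in a random proportion. Under diffusive scaling the energy density follows the heat equation.

How likely is it to follow a different path? Macroscopic fluctuation theory \cite{MFT} predicts that on a torus of side $N$, a path $\rho$ with
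\begin{equation}\label{eq:FP}
 \partial_t\rho=\Delta\rho-\dv(\rho b)
\end{equation}
has a dynamical cost proportional to $N^d\iint|b|^2$. Bertini, Gabrielli and Lebowitz \cite{BGL} derived this formula heuristically and named two obstacles to a proof \cite[Section 3.3]{BGL}. The mobility $\rho^2$ is quadratic while the equilibrium law has only exponential tails, so the usual replacement lemma is unavailable. The usual approximation of rough paths by smooth ones does not apply either.

We answer the question for all $d\ge2$ (Theorem~\ref{thm:main}). The energy splits into a bulk, which diffuses, and a condensate, which occupies a vanishing fraction of the sites. The bulk is controlled by a drift $b$, at the predicted quadratic cost, and also by a sink, at a linear cost. Moving the condensate and returning it to the bulk are free. Keeping it is free for $d\ge3$. For $d=2$ keeping it costs exactly as much as stopping the four clocks around one site. The prediction is correct for small smooth fluctuations and false in general (Corollary~\ref{cor:mft}).

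Matching upper and lower bounds seem to be new in every dimension $d\ge 2$. The closest work is that of Heydecker \cite{Hey}. He proved the lower bound derived in \cite{BGL} on a restricted class of paths, in all dimensions, and discovered that pathological trajectories have finite cost when $d\ge2$. Our theorem gives the exact cost of every trajectory. Giardin\`a and Sasamoto \cite{GS} prove large deviation principles for $su(1,1)$ models in another regime, where the lattice is fixed and the spin tends to infinity. The classical theory for the exclusion process and the Ginzburg--Landau model is in \cite{KOV,DV}; for zero-range processes see Fehrman and Gess \cite{FG}.

Several of our ingredients have precedents. The dual process is the hidden temperature process of De Masi, Ferrari and Gabrielli \cite{DFG}, generalized in \cite{GRT}. The separation of bulk and condensate is a form of the biting lemma \cite{BC}. The sink is charged for violating an entropy inequality, as in the Jensen--Varadhan functional \cite{Var}, and entropy inequalities take the place of the local energy balance in the weak theory of heat-conducting fluids \cite{FN}.

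The main feature of the proof is that it uses no replacement lemma for the energies. We work with the dual process, whose values are bounded. M\"obius covariance supplies a family of supermartingales for the upper bound and a change of measure with explicit entropy for the lower bound. We do not treat $d=1$, where the transport of a condensate is not negligible, nor systems with reservoirs.

Section~\ref{sec:prelim} introduces the model and its dual, and Section~\ref{sec:results} states the results. Section~\ref{sec:edge} contains the computations for a single edge. The proofs occupy Section~\ref{sec:proofs}. Two inequalities on the planar lattice are deferred to Appendix~\ref{app:lattice}.

\section{Preliminaries}\label{sec:prelim}

We define the model, recall its duality, and state the prediction of macroscopic fluctuation theory. Throughout, $d\ge2$, $\alpha>0$ and $T>0$ are fixed.

\subsection{The KMP model}
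Let $\Lambda=(\Z/N\Z)^d$. Edges are written $e=(i,j)$, where $j=i+e_l$ and $e_l$ is a unit coordinate vector. Each edge has a Poisson clock of rate $2N^2$, and each ring carries an independent \emph{mark} $U$ with law $\mathrm{Beta}(\alpha,\alpha)$. The rings and marks together are called the \emph{noise}. At a ring of $e$ the energies $X\in(0,\infty)^\Lambda$ are updated by
\[
 (X_i,X_j)\longmapsto\bigl(U(X_i+X_j),\,(1-U)(X_i+X_j)\bigr).
\]
Initially the energies are independent Gamma variables with shape $\alpha$ and mean $1$. This law is stationary. We write $\PP$ for the joint law of the initial energies and the noise. The original model has $\alpha=1$. For general $\alpha$ the model is the instantaneous thermalization of the $su(1,1)$ chain with Bargmann index $\alpha/2$ \cite{CGGR}.

Expectation over a single mark is denoted by $\EU$. With $\kappa=\alpha/(2\alpha+1)$,
\[
 \EU U^2=(1-\kappa)/2,\qquad \EU(2U-1)^2=\kappa/\alpha .
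\]
For functions on $\Lambda$ we put
\[
 \la f\ra=N^{-d}\sum_if_i,\quad \la f,g\ra=\la fg\ra,\quad \nabla_ef=f_j-f_i,\quad \mathcal D(f)=N^{2-d}\sum_e(\nabla_ef)^2 .
\]
Continuous functions on the unit torus $\T^d$ are evaluated at the points $i/N$, and lattice functions are extended to $\T^d$ as step functions. Unless indicated otherwise, $\int$ is over $\T^d$ and $\iint$ is over $[0,T]\times\T^d$.

Let $\mathcal M$ be the set of finite measures $\pi=\pi_t(\dd x)\dd t$ on $[0,T]\times\T^d$ whose \emph{mass} $m=\pi_t(\T^d)$ does not depend on $t$. It carries the weak topology. The \emph{empirical energy} is the random element
\[
 \pi^N=N^{-d}\sum_iX_t(i)\,\delta_{i/N}(\dd x)\,\dd t\in\mathcal M .
\]

\subsection{Duality and M\"obius covariance}
An update multiplies the row vector $X$ by a stochastic matrix. Hence $X_t=X_{t'}K_{t',t}$, where the stochastic matrix $K_{t',t}$ depends only on the noise in $(t',t]$. For a function $w_0$ on $\Lambda$, the \emph{dual process} $w_r=K_{t-r,t}w_0$ satisfies
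\begin{equation}\label{eq:duality}
 \la X_{t-r},w_r\ra=\la X_t,w_0\ra .
\end{equation}
It is a Markov process in the backward time $r$. At a ring of $(i,j)$, both $w_i$ and $w_j$ are replaced by $Uw_i+(1-U)w_j$. In particular $\min w_r$ is nondecreasing and $\max w_r$ is nonincreasing.

In the Gamma representation of \cite{FJW}, the exponential vectors are multiples of the functions $\exp(-\sum_iw_iX_i)$. By \eqref{eq:duality}, the dual process describes the action of the dynamics on them. The group acts on the same vectors by M\"obius transformations of $w$, with a multiplier. So the symmetry says that a M\"obius transform of a dual process is again a dual process after a change of measure. Lemma~\ref{lem:mobius} proves the form of this statement that we need.

We shall use the following standard fact. Suppose that a factor $a_{t,e}(U)>0$ is attached to a possible ring of $e$ at time $t$, and that the function $a_{t,e}$ is determined by the noise strictly after $t$. Then
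\begin{equation}\label{eq:Z}
 Z=\prod_{\text{rings}}a_{t,e}(U)\cdot\exp\Bigl(2N^2\int_0^T\sum_e(1-\EU a_{t,e})\,\dd t\Bigr)
 \quad\text{satisfies}\quad \E_\PP Z\le1 .
\end{equation}

\subsection{Macroscopic fluctuation theory}
For $\pi\in\mathcal M$ with a smooth positive density, also written $\pi$, the predicted rate is
\[
 I_{\mathrm{MFT}}(\pi)=\alpha\Bigl(m-1-\int\log\pi_0+\frac14\inf_b\iint|b|^2\Bigr).
\]
The infimum is over the smooth vector fields $b$ for which $\pi$ solves \eqref{eq:FP}. The first three terms are the cost of the initial profile.

\section{Main results}\label{sec:results}

\subsection{The cost of the bulk}
The natural variable for the bulk is the entropy density $s=\log\rho$. Call $\varphi$ a \emph{test function} if it is a smooth map from $[0,T]\times\T^d$ to $[0,1]$ that equals $1$ near $t=0$ and $0$ near $t=T$. We always write $\chi=\varphi(1-\varphi)$.

\begin{definition}\label{def:J}
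Let $\rho\ge0$ be integrable on $[0,T]\times\T^d$ and let $s=\log\rho$. If $s\in L^\infty(0,T;L^1)$ and $\nabla s\in L^2$, put
\[
 \mathcal J(\rho)=\sup_\varphi\iint\Bigl(s\,\partial_t\varphi-\nabla\chi\cdot\nabla s+\chi|\nabla s|^2-|\nabla\varphi|^2\Bigr),
\]
with the supremum over all test functions. Otherwise put $\mathcal J(\rho)=\infty$.
\end{definition}

This is a convex functional of $s$. Its meaning is easiest to see for smooth positive $\rho$. Given a smooth vector field $b$, define the \emph{sink rate} $\nu$ and the cost $\mathcal C$ by
\[
 \partial_t\rho=\Delta\rho-\dv(\rho b)-\nu\rho,\qquad
 \mathcal C(\rho,b)=-\int\log\rho_0+\iint\Bigl(\frac14|b|^2+\nu_+\Bigr).
\]

\begin{prop}\label{prop:smooth}
If $\rho$ is smooth and positive, then $\mathcal J(\rho)=\inf_b\mathcal C(\rho,b)$.
\end{prop}

The proposition is proven in Section~\ref{sec:approx}.

\subsection{The large deviation principle}
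For $\pi\in\mathcal M$ of mass $m$, define
\begin{equation}\label{eq:I}
 I(\pi)=\inf_{\rho\le\pi}\Bigl\{\alpha\bigl(m-1+\mathcal J(\rho)\bigr)+8\cdot\1_{\{d=2\}}\,\bigl|\{t:\textstyle\int\rho_t<m\}\bigr|\Bigr\}.
\end{equation}
Here $\rho\le\pi$ means $\rho\,\dd x\,\dd t\le\pi$, and $|\cdot|$ is Lebesgue measure on $[0,T]$.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\alpha>0$. The function $I$ has compact level sets, and for every Borel set $A\subset\mathcal M$,
\begin{align*}
 -\inf_{A^\circ}I&\le\liminf_{N\to\infty}N^{-d}\log\PP(\pi^N\in A)\\
 &\le\limsup_{N\to\infty}N^{-d}\log\PP(\pi^N\in A)\le-\inf_{\overline A}I .
\end{align*}
\end{theorem}

The theorem is proven in Sections~\ref{sec:bulk}--\ref{sec:approx}.

\begin{remark}
In \eqref{eq:I}, $\rho$ is the bulk and $\pi-\rho$ is the condensate. The condensate need not be singular, because a rapidly moving atom can approximate any measure. The constant $8$ is the number of edges at a site times the clock rate $2$. It depends neither on $\alpha$ nor on the size of the condensate.
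\end{remark}

\subsection{Comparison with macroscopic fluctuation theory}

\begin{cor}\label{cor:mft}\leavevmode
\begin{enumerate}[(a)]
\item For smooth positive $\pi\in\mathcal M$ we have $I(\pi)\le I_{\mathrm{MFT}}(\pi)$. Equality holds in a $C^\infty$-neighborhood of every positive constant.
\item If $\pi\ge a$ for a constant $a>0$, then $I(\pi)\le\alpha(m-1-\log a)+8T\1_{\{d=2\}}$. In particular, for $\eps\in(0,1)$ and a nonconstant smooth function $f:\T^d\to[-1,1]$, the profile $\pi_t(x)=1+\eps f(nx)$ has $I(\pi)<I_{\mathrm{MFT}}(\pi)$ for all large $n\in\N$.
\item If $d\ge3$, then $I$ is convex.
\end{enumerate}
\end{cor}

The corollary is proven in Section~\ref{sec:cor}.

\section{The two-site case: M\"obius covariance on one edge}\label{sec:edge}

The symmetry enters the proofs only through the next lemma. It says that the inversion $w\mapsto1/w$ turns a random average into a random average with a tilted mark.

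\begin{lemma}\label{lem:mobius}
Let $v_1,v_2>0$, let $U$ have law $\mathrm{Beta}(\alpha,\alpha)$, and put
\[
 z=Uv_1+(1-U)v_2,\qquad U'=Uv_1/z,\qquad Y=(v_1v_2/z^2)^\alpha .
\]
The density of the law of $U'$ with respect to $\mathrm{Beta}(\alpha,\alpha)$, evaluated at $U'$, is $1/Y$. In particular $\EU Y=1$.
\end{lemma}

\begin{proof}
In the variable $\log(u/(1-u))$, the Beta law has density proportional to $(u(1-u))^\alpha$, and the map $U\mapsto U'$ is a translation. The density in question is therefore $(U(1-U))^\alpha/(U'(1-U'))^\alpha=1/Y$.
\end{proof}

The law of $Y$ depends only on $\delta=\log(v_2/v_1)$.

\begin{lemma}\label{lem:Y}
Uniformly for $p$ in a compact subset of $(0,1)$, there is $c>0$ with
\[
 \EU Y^p=1-\tfrac12\alpha\kappa\,p(1-p)\delta^2+O(|\delta|^3),\qquad \EU Y^p\le1-c\min(\delta^2,1),
\]
and $\EU Y^p\to0$ as $|\delta|\to\infty$.
\end{lemma}

\begin{proof}
We have $Y=1+\alpha(2U-1)\delta+O(\delta^2)$ for small $\delta$. Expand $Y^p$ to second order in $Y-1$ and use $\EU Y=1$; this gives the first formula. As $|\delta|\to\infty$ we have $Y\to0$ almost surely, and $Y^p$ is uniformly integrable. Finally, $\EU Y^p<1$ for $\delta\ne0$ by Jensen's inequality, so the second formula follows by continuity.
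\end{proof}

\section{Proofs}\label{sec:proofs}

For $\pi\in\mathcal M$ put
\[
 I^-(\pi)=-\inf_O\limsup_{N\to\infty}N^{-d}\log\PP(\pi^N\in O),
\]
with the infimum over the neighborhoods $O$ of $\pi$. Define $I^+$ in the same way with $\liminf$. Both functions are lower semicontinuous, and $I^-\le I^+$. Sets of bounded mass are relatively compact, and the conserved total energy is a sum of independent Gamma variables. Hence $\pi^N$ is exponentially tight. By \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}, Theorem~\ref{thm:main} follows from the \emph{upper bound} $I\le I^-$ and the \emph{lower bound} $I^+\le I$.

\subsection{Bulk and condensate}\label{sec:bulk}
Until the end of Section~\ref{sec:storage} we fix $\pi$ of mass $m$ with $h=I^-(\pi)<\infty$.

For $M\in\N$ let $\pi^{N,M}$ be the space-time empirical measure of $X\wedge M$. The sequence $(\pi^{N,M})_{M}$ takes values in a compact metric space. Cover this space by finitely many small balls, select the most likely one, and let the radius tend to zero. We obtain a subsequence of $N$, densities $\rho^M$, and events $E_N$ with
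\[
 \PP(E_N)\ge\exp\bigl(-N^d(h+o(1))\bigr)
\]
on which $\pi^N\to\pi$ and $\pi^{N,M}\to\rho^M$ uniformly, for each $M$. Let $\Q=\PP(\,\cdot\mid E_N)$, and let $\E$ denote expectation under $\Q$. We pass to further subsequences without comment.

The densities $\rho^M$ increase to a density $\rho\le\pi$. Choose $M_N\to\infty$ so slowly that the empirical measure of $\bar X=X\wedge M_N$ converges to $\rho$. Then, uniformly on $E_N$,
\begin{equation}\label{eq:UI}
 \lim_{M\to\infty}\lim_{N\to\infty}\int_0^T\la(\bar X_t-M)_+\ra\,\dd t=\lim_{M\to\infty}\iint(\rho-\rho^M)=0 .
\end{equation}
Put $\sigma_t=m-\int\rho_t$. We shall prove that
\begin{equation}\label{eq:goal}
 h\ge\alpha\bigl(m-1+\mathcal J(\rho)\bigr)+8\cdot\1_{\{d=2\}}|\{\sigma>0\}| .
\end{equation}

The set $S_t=\{i:X_t(i)>M_N\}$ has $o(N^d)$ elements, so it takes only $\e^{o(N^d)}$ values on $E_N$. Suppose that a variable $Z>0$ is built from the sets $S_t$ at a fixed number of deterministic times. Suppose also that $\E_\PP Z\le1$ whenever these sets are replaced by deterministic ones. Summing over the possible sets and applying Jensen's inequality gives
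\begin{equation}\label{eq:entropy}
 N^{-d}\,\E\log Z\le h+o(1).
\end{equation}

A \emph{window} is an interval $[t-\tau,t]\subset[0,T]$. Given a smooth function $c\ge0$ and $\eps\in[0,1]$, its \emph{window process} is
\[
 w_r=K_{t-r,t}w_0\quad(0\le r\le\tau),\qquad w_0=c\,\1_{\Lambda\setminus S_t}+\eps\1_{S_t}.
\]
By \eqref{eq:duality},
\begin{equation}\label{eq:onesided}
 \la\bar X_{t-r},w_r\ra\le\la\bar X_t,c\ra+\eps\la X_t\ra .
\end{equation}

\begin{lemma}\label{lem:apriori}
Let $w^k$ be the processes of non-overlapping windows of length $\tau$, with the same $c$ and $\eps$. Then
\[
 \sum_k\E\Bigl[\la(w^k_\tau-c)^2\ra+\int_0^\tau\mathcal D(w^k_r)\,\dd r\Bigr]\le C+o(1).
\]
The constant does not depend on $\tau$, and the error is uniform in the position of the windows.
\end{lemma}

\begin{proof}
Let $G$ be the jump of $\sum_i(w_i-c_i)^2$ at a ring of $e$. Then $|G|\le C|\nabla_ew|$ and $\EU G=-\kappa(\nabla_ew)^2+\nabla_ec\,\nabla_ew$. For a small fixed $\lambda>0$ it follows that
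\[
 1-\EU\e^{\lambda G}\ge\tfrac14\lambda\kappa(\nabla_ew)^2-CN^{-2}.
\]
Apply \eqref{eq:entropy} to \eqref{eq:Z} with $a=\e^{\lambda G}$, and note that $\la(w_0^k-c)^2\ra\to0$.
\end{proof}

\begin{lemma}\label{lem:conv}
For every continuous $c$ we have $\E\int_0^T|\la\bar X_t,c\ra-\int\rho_tc|\,\dd t\to0$. For every window process,
\[
 \E\int_0^\tau\Bigl|\la\bar X_{t-r},w_r\ra-\int\rho_{t-r}w_r\Bigr|\,\dd r\to0 .
\]
\end{lemma}

\begin{proof}
For the first claim we may take $c$ smooth with values in $[0,1]$. Put $f_t=\la\bar X_t,c\ra$. By \eqref{eq:onesided} with $\eps=0$,
\[
 f_{t-\tau}-f_t\le M\la|w_\tau-c|\ra+\la(\bar X_{t-\tau}-M)_+\ra .
\]
Apply Lemma~\ref{lem:apriori} to a grid of mesh $\tau$ and integrate over the offset of the grid. The first term on the right then has expected time integral at most $CM\sqrt\tau+o(1)$. The second is controlled by \eqref{eq:UI}. Since $\int_\tau^T(f_{t-\tau}-f_t)\dd t=O(\tau)$, the one-sided bound implies
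\[
 \lim_{\tau\to0}\limsup_{N\to\infty}\E\int_\tau^T|f_{t-\tau}-f_t|\,\dd t=0 .
\]
So $f$ is close to its averages over short time intervals. These converge to the corresponding averages of $\int\rho_tc$, and the first claim follows. It extends to indicators of cubes.

For the second claim, replace $w_r$ by its averages over cubes of side $1/n$. By the Poincar\'e inequality and Lemma~\ref{lem:apriori}, the expected $L^1$ error in space and time is $O(1/n)$. Since $w$ is bounded, \eqref{eq:UI} shows that this error is harmless as $n\to\infty$. For the averaged function we use the first claim.
\end{proof}

\subsection{Microscopic gradients of the dual process}
The gradient of $w$ fluctuates on the same scale as its mean. The sharp constant in the upper bound depends on the size of these fluctuations.

Consider a window process with $c>0$ and $\eps>0$, and put $\ell=\log w$. Sample $r$ from Lebesgue measure on $[0,\tau]$ and $i$ uniformly from $\Lambda$. Consider the law under $\Q$ of
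\[
 \bigl(r,\ i/N,\ (H_y)_{y\in\Z^d}\bigr),\qquad H_y=N\bigl(\ell_r(i+y)-\ell_r(i)\bigr).
\]
By Lemma~\ref{lem:apriori} each $H_y$ has bounded second moment, so these laws converge along a subsequence. Let $\E_{r,x}$ denote the limit, conditioned on the first two coordinates. Under $\E_{r,x}$ the field $g(y)=(H_{y+e_l}-H_y)_{l\le d}$ is stationary and square integrable. Write $g=g(0)$.

\begin{lemma}\label{lem:gradient}
For almost all $(r,x)$ we have $\kappa\,\E_{r,x}|g|^2\ge|\E_{r,x}g|^2$.
\end{lemma}

\begin{proof}
Fix $y$ with $|y|_1\ge2$, a smooth function $\psi(r,x)$, and $\Phi\in C^2_c(\mathbb R)$. The process
\[
 F_r=\sum_i\psi(r,i/N)\,\Phi\bigl(N(\ell_r(i+y)-\ell_r(i))\bigr)
\]
has bounded jumps $G$, whose sum is $O(N^d)$. Apply \eqref{eq:entropy} to \eqref{eq:Z} with $a=\e^{\pm G/N}$. We get $N^{-d}\,\E\int_0^\tau\sum_e\EU G\,\dd r=O(1/N)$.

No edge contains both $i$ and $i+y$. For $v\in\{\pm e_1,\dots,\pm e_d\}$ put $p=H_v$ and $q=H_{y+v}-H_y$. In the limit, and since $\psi$ is arbitrary,
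\[
 \sum_v\E_{r,x}\EU\bigl[\Phi(H_y-Up)+\Phi(H_y+Uq)-2\Phi(H_y)\bigr]=0 .
\]
By dominated convergence this extends to $\Phi(z)=z^2$, which gives
\[
 \sum_v\E_{r,x}\Bigl[H_y(q-p)+\frac{1-\kappa}2(p^2+q^2)\Bigr]=0 .
\]
By stationarity $H_y+q-p$ has the same law as $H_y$. Therefore $\E_{r,x}[H_y(q-p)]=-\frac12\E_{r,x}(q-p)^2$, and we obtain
\[
 \E_{r,x}[g(0)\cdot g(y)]=\kappa\,\E_{r,x}|g|^2\qquad(|y|_1\ge2).
\]
Hence the average of $g(y)$ over a large cube has second moment tending to $\kappa\E_{r,x}|g|^2$. Its mean is $\E_{r,x}g$.
\end{proof}

\subsection{The entropy inequality. Proof of the upper bound}\label{sec:upper}
For $d=2$ we need one more ingredient. A \emph{flagging} assigns to each time $t$ a set $\mathsf F_t$ of zero or four edges. This set must be determined by the noise strictly after $t$ and by the sets $S_{t'}$ at a fixed number of deterministic times. Let $\mathsf n$ be the number of rings on flagged edges.

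\begin{prop}\label{prop:flag}
Let $d=2$. For every $\delta>0$ there is a flagging such that, for large $N$,
\[
 \E|\{t:\mathsf F_t\ne\emptyset\}|\ge|\{\sigma>0\}|-\delta,\qquad \E\,\mathsf n\le\delta N^2 .
\]
\end{prop}

This is proven in Section~\ref{sec:storage}. For $d\ge3$ no edge is flagged.

\begin{proof}[Proof of \eqref{eq:goal}]
Call $t$ \emph{regular} if it is a Lebesgue point of $t\mapsto\rho_t\in L^1$ and $\E|\la\bar X_t,c\ra-\int\rho_tc|\to0$ for all continuous $c$. By Lemma~\ref{lem:conv}, almost every $t$ is regular along a subsequence. Write $s=\log\rho$. For continuous $\varphi>0$ on $\T^d$ we shall use
\begin{equation}\label{eq:legendre}
 \sup_{c}\int(\varphi\log c-\rho_tc)=\int\varphi\,(\log\varphi-1-s_t).
\end{equation}
The supremum is the same over smooth and over measurable functions $c$ that are bounded away from $0$ and $\infty$.

\emph{Step 1: the initial cost.} Let $t_0$ be regular and put $w=c\1_{\Lambda\setminus S_{t_0}}+\eps\1_{S_{t_0}}$ with $c,\eps>0$. For a deterministic set in place of $S_{t_0}$, the variable
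\[
 Z_0=\prod_iw_i^\alpha\exp\bigl(\alpha(1-w_i)X_{t_0}(i)\bigr)
\]
has $\PP$-mean one and is independent of the noise after $t_0$. Moreover,
\[
 \liminf N^{-d}\,\E\log Z_0\ge\alpha\Bigl(m-\eps m+\int(\log c-\rho_{t_0}c)\Bigr).
\]
Optimizing over $\eps$ and $c$ turns the right side into $\alpha(m-1-\int s_{t_0})$. By \eqref{eq:entropy} this is at most $h$. Since also $\int\rho_{t_0}\le m$, we get $s\in L^\infty(0,T;L^1)$.

\emph{Step 2: the supermartingale.} Let $\varphi:[0,T]\times\T^d\to(0,1)$ be smooth, let $\xi$ be a smooth vector field, and put $\zeta=2\chi\xi-\nabla\chi$. Let $\tau=T/(n+1)$ be small. Choose $t_0\in(0,\tau)$ so that the times $t_k=t_0+k\tau$, $0\le k\le n$, are regular. On the window $[t_{k-1},t_k]$ consider the window process $w$ with data $c_k>0$ and $\eps>0$. Put $\ell=\log w$ and
\[
 \varphi^k_r=\varphi_{t_k}-r\dv\zeta_{t_k}\in(0,1),\qquad\chi^k=\varphi^k(1-\varphi^k).
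\]
By \eqref{eq:onesided}, Lemma~\ref{lem:conv} and the Lebesgue point property, there are deterministic times $r_N\le\tau$ with $r_N\to\tau$ and
\begin{equation}\label{eq:link}
 \E\int\rho_{t_{k-1}}w_{r_N}\le\int\rho_{t_k}c_k+\eps m+o(1).
\end{equation}

For a ring in this window at backward time $r\le r_N$, let $a$ be the factor by which the ring changes $\prod_iw_i^{-\alpha\varphi^k_r(i/N)}$. For all other rings let $a=1$. Then multiply $a$ by $\e^{-\beta}$ if the edge is flagged and the time is later than $t_0$; here $\beta>0$ is a constant. We apply \eqref{eq:entropy} to $Z_0Z$, with $Z$ as in \eqref{eq:Z}.

Apart from the flags, the rings of the window contribute to $N^{-d}\log Z$ the amount
\[
 \alpha\Bigl(\la\varphi^k_0,\ell_0\ra-\la\varphi^k_{r_N},\ell_{r_N}\ra-\int_0^{r_N}\la\dv\zeta_{t_k},\ell_r\ra\,\dd r\Bigr).
\]
The first term in the bracket tends to $\int\varphi^k_0\log c_k$. By \eqref{eq:legendre} and \eqref{eq:link}, the expectation of the second term, with its sign, is at least
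\[
 \int\varphi^k_\tau(1+s_{t_{k-1}}-\log\varphi^k_\tau)-\int\rho_{t_k}c_k-\eps m-o(1).
\]
After a summation by parts, the expectation of the third tends to $\int_0^\tau\!\int\zeta_{t_k}\cdot\E_{r,x}g$.

Next consider the exponential in \eqref{eq:Z}. For an unflagged edge $e=(i,j)$ in direction $e_l$,
\[
 \EU a=\exp\bigl(\tfrac\alpha2\nabla_e\varphi^k\,\nabla_e\ell\bigr)\,\EU Y^{(\varphi^k_i+\varphi^k_j)/2},
\]
where $Y$ is formed from $w_i$ and $w_j$. View $2N^2(1-\EU a)$ as a function of $g_l=N\nabla_e\ell$. By Lemma~\ref{lem:Y} it is bounded below uniformly in $N$, and it converges locally uniformly to $\alpha(\kappa\chi^kg_l^2-g_l\partial_l\varphi^k)$. For a flagged edge it is at least $2N^2(1-\e^{-\beta})-C$. We apply Fatou's lemma to the unflagged edges. The omission of four edges does not matter, as one sees by truncating from above. Together with the third term above, and by Lemma~\ref{lem:gradient}, the limit is at least
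\[
 \alpha\int_0^\tau\!\!\int\E_{r,x}\bigl[\kappa\chi^k|g|^2+(\zeta_{t_k}-\nabla\varphi^k)\cdot g\bigr]\ge-\alpha\int_0^\tau\!\!\int\frac{|\zeta_{t_k}-\nabla\varphi^k|^2}{4\chi^k}.
\]
For $d=2$, by Proposition~\ref{prop:flag}, the flags contribute in addition at least
\[
 8(1-\e^{-\beta})\bigl(|\{\sigma>0\}|-\delta-\tau\bigr)-\beta\delta .
\]

\emph{Step 3: the limits.} Let $\delta\to0$, then $\beta\to\infty$ and $\eps\to0$. Optimize over $c$ and the $c_k$ with \eqref{eq:legendre}. Since $\int\varphi^k_\tau=\int\varphi_0^k$, the window contributes $\alpha$ times
\[
 \int\varphi^k_\tau(s_{t_{k-1}}-\log\varphi^k_\tau)-\int\varphi^k_0(s_{t_k}-\log\varphi^k_0)-\int_0^\tau\!\!\int\frac{|\zeta_{t_k}-\nabla\varphi^k|^2}{4\chi^k}.
\]
From $\zeta-\nabla\varphi=2(1-\varphi)(\varphi\xi-\nabla\varphi)$ one computes
\[
 \frac{\zeta\cdot\nabla\varphi}{\varphi}+\frac{|\zeta-\nabla\varphi|^2}{4\chi}=\chi|\xi|^2+|\nabla\varphi|^2 .
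\]
With $\varphi$, $\xi$ and $\zeta$ evaluated at $t_k$, the contribution is therefore $\alpha$ times
\[
 \int\varphi\,(s_{t_{k-1}}-s_{t_k})-\tau\int\bigl(s_{t_{k-1}}\dv\zeta+\chi|\xi|^2+|\nabla\varphi|^2\bigr)+O(\tau^2).
\]

Now take $\varphi=\eta+(1-2\eta)\tilde\varphi$, where $\tilde\varphi$ is a test function. Add the term from Step~1 and sum by parts in $k$. The boundary terms are $O(\eta)$ because $s\in L^\infty(0,T;L^1)$. Average over $t_0$, let $\tau\to0$, and then let $\eta\to0$. For every test function $\varphi$ and every $\xi$ we get
\[
 h\ge\alpha\bigl(m-1+\mathcal L(s;\varphi,\xi)\bigr)+8\cdot\1_{\{d=2\}}|\{\sigma>0\}|,
\]
where
\begin{equation}\label{eq:L}
 \mathcal L(s;\varphi,\xi)=\iint\Bigl(s\bigl(\partial_t\varphi-\dv(2\chi\xi-\nabla\chi)\bigr)-\chi|\xi|^2-|\nabla\varphi|^2\Bigr).
\end{equation}
Choose first for $\varphi$ a nonincreasing function of $t$ that equals $1/2$ on an arbitrary compact subinterval of $(0,T)$. Varying $\xi$ shows that $\nabla s\in L^2$. For general $\varphi$, let $\xi\to\nabla s$ in $L^2$. This proves \eqref{eq:goal}, and hence $I\le I^-$.
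\end{proof}

\subsection{Storing energy in the plane. Proof of Proposition~\ref{prop:flag}}\label{sec:storage}
We follow the minimum of a dual process that starts at zero on the condensate. The minimum can stay nearly constant only if it is cut off from the rest of the lattice.

\begin{proof}
We choose large constants $A$, $B$, $R$, then a small $\eps\le1/2$, and then a small $\tau\le1/A$. Consider the windows of a grid of mesh $\tau$, whose offset is fixed at the end. In the window $[t-\tau,t]$ let $y_r=K_{t-r,t}\1_{\Lambda\setminus S_t}$. Given a \emph{level} $\lambda<\min y$, put
\[
 u_i=\log\frac{1-\lambda}{y_i-\lambda}\ge0,\qquad\mathcal E(u)=\sum_e\min\bigl((\nabla_eu)^2,1\bigr).
\]
The level starts at $-\eps$. Whenever
\begin{equation}\label{eq:raise}
 \mathcal E(u)\le B\qquad\text{and}\qquad\lambda+2/N\le\min(\eps,\min y),
\end{equation}
we raise it by $1/N$, and we repeat this at once until \eqref{eq:raise} fails. The window is \emph{abandoned} as soon as $\la u\ra>A\tau$. Until then, whenever at least four edges have $|\nabla_eu|\ge R$, we flag the first four in a fixed order. This defines a flagging. We always have $y-\lambda\ge1/N$, so $u\le\log(2N)$.

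One raise increases $u_i$ by at most $4(\e^{u_i}-1)/N$, and a window has at most $2\eps N$ raises. By Lemma~\ref{lem:lattice}(a), the raises in one window increase $\sum_iu_i$ by at most $8\eps C_B(A\tau N^2+N)$. At the start of the window $\sum_iu_i=o(N^2)$. We choose $\eps$ so small that $8\alpha\eps C_BAT\le1$.

By Lemma~\ref{lem:Y} there is $\gamma=\gamma(R)$, tending to infinity with $R$, such that $\e^\gamma\EU Y^{1/2}\le1/2$ whenever $|\log(v_2/v_1)|\ge R$. Until the window is abandoned, let $a$ be the factor by which a ring changes $\exp(\frac\alpha2\sum_iu_i)$, multiplied by $\e^\gamma$ on flagged edges. The first factor is $Y^{1/2}$, formed from $y_i-\lambda$ and $y_j-\lambda$. Hence $\sum_e(1-\EU a)\ge c\,\mathcal E(u)$, with $c$ independent of our parameters. Now \eqref{eq:Z} and \eqref{eq:entropy} give, for large $N$,
\begin{equation}\label{eq:budget}
 \E\Bigl[\frac\alpha2A\tau\,\#\{\text{abandoned windows}\}+\gamma N^{-2}\mathsf n+2c\int\mathcal E(u)\,\dd t\Bigr]\le h+1 .
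\end{equation}
The integral runs over all windows, up to their abandonment. For $R$ large we get $\E\,\mathsf n\le\delta N^2$. For $A$ large the abandoned windows have expected total length at most $\delta/3$. For $B$ large the same holds for the remaining times at which $\mathcal E(u)>B$.

Suppose that a window is not abandoned and that $\min y_\tau\le\eps$. Then $\min y\le\eps$ throughout the window. At a time with $\mathcal E(u)\le B$, the second condition in \eqref{eq:raise} fails, so $\max u\ge\log(N/4)$. By Lemma~\ref{lem:lattice}(b), four edges are flagged at that time.

It remains to count these windows. Put $\sigma^N_t=\la X_t-\bar X_t\ra$. In a window that is not abandoned, $\la1-y_\tau\ra\le2\la u\ra\le2A\tau$. By \eqref{eq:duality},
\[
 \sigma^N_t\le\la X_{t-\tau},1-y_\tau\ra\le2A\sqrt\tau+\la(\bar X_{t-\tau}-\tau^{-1/2})_+\ra+\sigma^N_{t-\tau}(1-\min y_\tau).
\]
Thus $\min y_\tau\le\eps$ provided that
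\begin{equation}\label{eq:survive}
 \sigma^N_t-(1-\eps)\sigma^N_{t-\tau}>2A\sqrt\tau+\la(\bar X_{t-\tau}-\tau^{-1/2})_+\ra .
\end{equation}
Let $N\to\infty$ and then $\tau\to0$. By Lemma~\ref{lem:conv} and \eqref{eq:UI}, the left side tends to $\eps\sigma_t$ and the right side to $0$, in $L^1(\Q\otimes\dd t)$. For small $\tau$ and large $N$, the set of $t\in[\tau,T]$ that satisfy \eqref{eq:survive} therefore has expected measure at least $|\{\sigma>0\}|-\delta/3$. By averaging, there is a deterministic offset for which the windows satisfying \eqref{eq:survive} have at least this expected total length. Subtracting the two exceptional sets completes the proof.
\end{proof}

\subsection{Tilted flows. The lower bound for protocols}\label{sec:lower}
A \emph{protocol} consists of a mass $m$, times $0=t_0<\dots<t_n=T$, points $x_k\in\T^d$, and on each interval $[t_k,t_{k+1})$ a solution $(\rho,b)$ of \eqref{eq:FP}. We require that $\rho>0$ and $b$ are smooth up to the endpoints, and that $\sigma_k=m-\int\rho_{t_k}\ge0$. The \emph{path} of the protocol is $\pi_t=\rho_t+\sigma_k\delta_{x_k}$ for $t\in[t_k,t_{k+1})$. Its \emph{cost} is
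\begin{multline*}
 \alpha\Bigl(m-1-\int\log\rho_0+\frac14\iint|b|^2+\sum_{k=1}^{n-1}\int\log_+\frac{\rho_{t_k-}}{\rho_{t_k}}\Bigr)\\
 +8\cdot\1_{\{d=2\}}\sum_{k:\,\sigma_k>0}(t_{k+1}-t_k).
\end{multline*}

\begin{prop}\label{prop:protocol}
If $\pi$ is the path of a protocol, then $I^+(\pi)$ is at most its cost.
\end{prop}

We first describe the change of measure, which is a Doob transform with a lattice gauge field. In this subsection $\E$ is the expectation for the processes being constructed.

Take a time interval of length $\tau$, parametrized by backward time $r$, and a smooth vector field $b$. Take ordinary noise, with marks $\tilde U$. We may \emph{isolate} one site $o$, which means that its $2d$ clocks are switched off. Define a linear process $u$ as follows. At a ring of $(i,j)$ with $j=i+e_l$, put $A=b_l(r,i/N)/(2N)$ and
\begin{equation}\label{eq:twisted}
 u_i'=\tilde Uu_i+(1-\tilde U)\e^Au_j,\qquad u_j'=\e^{-A}u_i' .
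\end{equation}
Between rings let $\partial_ru=-(\frac12\dv b+\frac14|b|^2)u$.

Fix a positive solution $\theta$ with deterministic initial value. The \emph{tilted noise} has the same rings and the new marks $U=\tilde U\theta_i/\theta_i'$. For every solution $u$, the ratio $w=u/\theta$ is constant between rings and satisfies $w_i'=w_j'=Uw_i+(1-U)w_j$. Thus \emph{$u/\theta$ is a dual process for the tilted noise}.

By Lemma~\ref{lem:mobius} with $v_1=\theta_i$ and $v_2=\e^A\theta_j$, a new mark has likelihood ratio $(\theta_i'\theta_j'/\theta_i\theta_j)^\alpha$. The product of these ratios telescopes. By Jensen's inequality, the relative entropy of the tilted noise is at most
\begin{equation}\label{eq:tiltcost}
 \alpha N^d\Bigl(\la\log\E\theta_\tau-\log\theta_0\ra+\frac14\int_0^\tau\!\!\int|b|^2+o(1)\Bigr)+4dN^2\tau\,\1_{\{\text{a site is isolated}\}} .
\end{equation}

We need two laws of large numbers. Write $u\to c$ if $\E\la(u-c)^2\ra\to0$.

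\begin{lemma}\label{lem:lln}
Let $u_0$ be independent of the noise, with $u_0\to c_0$ for a smooth $c_0$. If $o$ is isolated, assume that $u_0(o)$ is bounded. Let $c$ solve $\partial_rc=\Delta c+b\cdot\nabla c$. Then $u_{r_N}\to c_r$ whenever $r_N\to r>0$.
\end{lemma}

\begin{proof}
Put $\delta_e=\e^Au_j-u_i$. At a ring, the mean change of $u_i^2+u_j^2$ is
\[
 (1-\e^{-2A})u_i\delta_e-\bigl(\kappa+O(1/N)\bigr)\delta_e^2\le-\tfrac\kappa2\delta_e^2+CN^{-2}u_i^2 .
\]
Let $\mathcal D'$ be the part of $\mathcal D$ that comes from the active edges. Then
\begin{equation}\label{eq:energy}
 \frac{\dd}{\dd r}\E\la u_r^2\ra+\frac\kappa2\,\E\mathcal D'(u_r)\le C\,\E\la u_r^2\ra .
\end{equation}

Let $f$ be a smooth solution of $-\partial_rf=\Delta f-\dv(bf)$. The martingale part of $\la u_r,f_r\ra$ has variance $O(N^{-d})$, by \eqref{eq:energy}. If no site is isolated, Taylor expansion shows that its drift is $o(1)\la|u_r|\ra$. Each inactive edge changes the drift by $O(N^{1-d}|\delta_e|)$. A neighbor $j$ of $o$ lies on a lattice line that avoids $o$, and along this line we find $u_j^2\le CN^{d-1}(\la u^2\ra+\mathcal D'(u))$. So the change is negligible. It follows that $\la u_{r_N},f\ra\to\int c_rf$ in mean square, for all smooth $f$.

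The Poincar\'e inequality on small cubes remains valid when one site is removed. Together with \eqref{eq:energy} it gives $\int_0^\tau\E\la(u_r-c_r)^2\ra\dd r\to0$. Applying \eqref{eq:energy} from times just before $r$, we get $\limsup\E\la u_{r_N}^2\ra\le\int c_r^2$. With the weak convergence, this proves the lemma.
\end{proof}

Partition $\Lambda$ into boxes whose sides lie between $L=\lceil\log^2N\rceil$ and $2L$.

\begin{lemma}\label{lem:lumps}
Let $b=0$, let $o$ be isolated, and let $c$ be smooth. Then $u_{1/N}\to c$ in each of the following cases.
\begin{enumerate}[(a)]
\item $u_0$ is deterministic, $|u_0|\le CL^d$, and its box averages converge uniformly to $c$.
\item $u_0$ is independent of the noise and $u_0\to c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Now \eqref{eq:energy} holds with $C=0$. By linearity, (b) follows from (a).

For (a), the mean $\E u_r$ evolves by the semigroup $p_r$ of the random walk with jump rate $N^2$ across active edges. Let $r\in[1/(2N),1/N]$. On the full torus the walk spreads over distance $\sqrt N$, and a shift by $O(L)$ changes its law by $O(L/\sqrt N)$ in total variation. From distance $N^{2/3}$ it reaches $o$ with superpolynomially small probability. The sites closer to $o$ are negligible because $|u|\le CL^d$. Hence $\la(\E u_r-c)^2\ra\to0$, uniformly for these $r$.

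The martingale $v\mapsto p_{r-v}u_v$ gives
\[
 \la\operatorname{Var}u_r\ra\le C\int_0^r\max_{j\ne o}p_{2(r-v)}(j,j)\;\E\mathcal D'(u_v)\,\dd v .
\]
We have $p_v(j,j)\le C(N^2v)^{-1/2}$ for $v\le1$, as on every connected graph of bounded degree with at least $N$ vertices. Also $\int_0^{1/N}\E\mathcal D'(u_v)\dd v\le CL^{2d}$. Averaging over $r\in[1/(2N),1/N]$, we find such a time with $\la\operatorname{Var}u_r\ra\le CL^{2d}N^{-1/2}$. Since $\E\la u_r^2\ra$ is nonincreasing, $\limsup\E\la u_{1/N}^2\ra\le\int c^2$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:protocol}]
By the entropy inequality, it suffices to construct laws of the initial energies and the noise with two properties. Under them $\pi^N\to\pi$ in probability, and their relative entropy with respect to $\PP$, divided by $N^d$, asymptotically exceeds the cost by as little as we please.

Let $o_k$ be a site nearest to $Nx_k$. We say that random configurations $X$ \emph{represent} $(\rho,\sigma,o)$ if
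\[
 \la X,w\ra-\int\rho c-\sigma w(o)\to0\quad\text{in probability}
\]
for all uniformly bounded random functions $w$, independent of $X$, such that $w\to c$ with $c$ smooth.

\emph{The initial energies.} For $i\ne o_0$ take independent Gamma variables with shape $\alpha$ and mean $\rho_0(i/N)$. At $o_0$ take a uniform variable in $[\sigma_0N^d+1,\sigma_0N^d+2]$. These energies represent $(\rho_0,\sigma_0,o_0)$. Their relative entropy is $\alpha N^d(m-1-\int\log\rho_0+o(1))$.

\emph{The drift.} On $[t_k,t_{k+1}]$, apart from an initial piece of length $o(1)$ reserved for the jump, use an independent tilted noise with field $b$ and $\theta_0=1$. Isolate $o_k$ if $\sigma_k>0$. By Lemma~\ref{lem:lln}, $\theta\to1$. Hence \eqref{eq:tiltcost} gives the drift term of the cost, and for $d=2$ also the last term.

A dual process started from $w\to c$ at a time $t\in(t_k,t_{k+1}]$ equals $u/\theta$, where $u$ starts from $\theta w$. It is bounded, so by Lemma~\ref{lem:lln} it converges to the solution of the equation adjoint to \eqref{eq:FP}. Its value at an isolated site does not change. If the energies represent $(\rho_{t_k},\sigma_k,o_k)$ at the start, then by \eqref{eq:duality} they represent $(\rho_{t-},\sigma_k,o_k)$ at time $t$.

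\emph{The jump.} Suppose that $X$ represents $(\rho_-,\sigma_{k-1},o)$ with $o=o_{k-1}$ and $\rho_-=\rho_{t_k-}$. Put $\rho_+=\rho_{t_k}$. Choose a smooth $\rho_*$ with $0<\rho_*<\min(\rho_-,\rho_+)$, close to this minimum. In each box $B$ pick a site $i_B\ne o$, and put
\[
 \theta_0=1+\sum_B|B|\,\Bigl(\frac{\rho_-}{\rho_*}-1\Bigr)(i_B/N)\,\1_{\{i_B\}} .
\]
For a time $1/N$ use an independent tilted noise with this $\theta_0$, with $b=0$, and with $o$ isolated. Let $K$ be its stochastic matrix. By Lemma~\ref{lem:lumps}(a), $\theta_{1/N}\to\rho_-/\rho_*$. By \eqref{eq:tiltcost} the entropy is at most $\alpha N^d(\int\log(\rho_-/\rho_*)+o(1))$.

Define $X'=(XK)\1_{\Lambda\setminus\{o\}}/\theta_0$. This differs from $XK$ only at $o$ and at the sites $i_B$. For bounded $w\to c$,
\[
 \la X',w\ra=\la X,u_{1/N}/\theta_{1/N}\ra,\qquad u_0=w\1_{\Lambda\setminus\{o\}} .
\]
The ratio is bounded, vanishes at $o$, and tends to $c\rho_*/\rho_-$ by Lemma~\ref{lem:lumps}. Hence $\la X',w\ra\to\int\rho_*c$. In particular the removed mass tends to $m-\int\rho_*=\sigma_k+\int(\rho_+-\rho_*)$.

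Redistribute the removed energy among $o_k$ and one independent uniform site in each box $B$, in the proportions $\sigma_k$ and $\int_{B/N}(\rho_+-\rho_*)$. The uniform sites sample $w-c$ with a vanishing mean absolute error. So the resulting configuration $X''$ represents $(\rho_+,\sigma_k,o_k)$.

It remains to pass from $XK$ to $X''$ by rings. The two configurations have the same total energy. They agree outside a tree with $n_N\le CN^dL^{1-d}$ vertices. With marks $0$ and $1$ we gather all the energy of the tree at its root. With suitable marks we then hand it out from the root. This takes at most $2n_N$ rings. Changing each mark by at most $N^{-2d}$ changes the outcome by $o(1)$ in the norm $\la|\cdot|\ra$.

On a time interval of length $N^{-d-2}$, we condition the noise to consist of exactly this sequence of rings, with marks of this precision. The event has probability at least $N^{-Cn_N}$. The entropy is thus $O(n_N\log N)$, which is $o(N^d)$ because $d\ge2$.

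By induction, $\la X_t,c\ra\to\int c\,\dd\pi_t$ in probability for smooth $c$ and all $t\notin\{t_0,\dots,t_n\}$. Hence $\pi^N\to\pi$. The entropy bounds add up by the chain rule.
\end{proof}

\subsection{Approximation. Proof of Proposition~\ref{prop:smooth} and of the lower bound}\label{sec:approx}
In terms of $s=\log\rho$, the sink rate is
\begin{equation}\label{eq:nu}
 \nu=\nu^0-\dv b-b\cdot\nabla s,\qquad\nu^0=\Delta s+|\nabla s|^2-\partial_ts .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
After integration by parts, the integral in Definition~\ref{def:J} equals
\begin{equation}\label{eq:ibp}
 -\int s_0+\iint\bigl(\varphi\nu^0-|\nabla\varphi-\varphi\nabla s|^2\bigr).
\end{equation}
This contains no time derivative of $\varphi$. By mollification and cutoff in time, the supremum does not change if we allow all measurable $\varphi$ with $0\le\varphi\le1$ and $\nabla\varphi\in L^2$.

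Consider $\iint(\frac14|b|^2+\varphi\nu)$ as a function of a smooth $b$ and a measurable $\varphi$ with values in $[0,1]$. It is convex in $b$. It is affine and continuous in $\varphi$, on a weak-$*$ compact convex set. Its maximum over $\varphi$ is $\iint(\frac14|b|^2+\nu_+)$. Its infimum over $b$ is the double integral in \eqref{eq:ibp} if $\nabla\varphi\in L^2$, and $-\infty$ otherwise. The minimax theorem \cite{Sion} concludes the proof.
\end{proof}

\begin{proof}[Proof of $I^+\le I$]
Let $\pi$ have mass $m$, and let $\rho\le\pi$ with $\mathcal J(\rho)<\infty$. We approximate $\pi$ by paths of protocols whose costs are asymptotically at most the expression in braces in \eqref{eq:I}. This suffices, by Proposition~\ref{prop:protocol} and the lower semicontinuity of $I^+$.

We construct the protocols on $[\delta,T-\delta]$, and we use $\mathcal J$ and $\mathcal C$ also for this interval. Afterwards we shift time by $\delta$ and continue with $b=0$. The extra cost is at most $16\delta$.

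\emph{Step 1: smoothing.} Let $s^\delta$ be a space-time mollification of $s=\log\rho$ at scale $\delta$, and put $\rho^\delta=\exp s^\delta$. By Jensen's inequality, $\rho^\delta$ is at most the mollification of $\rho$. Hence $\int\rho^\delta_t\le m$, and $\rho^\delta\to\rho$ in $L^1$. Small translates of a test function on $[\delta,T-\delta]$ are test functions on $[0,T]$. By convexity in $s$, therefore, $\mathcal J(\rho^\delta)\le\mathcal J(\rho)$. Proposition~\ref{prop:smooth} gives a smooth $b^\delta$ with $\mathcal C(\rho^\delta,b^\delta)\le\mathcal J(\rho)+\delta$.

Since $\int s^\delta_t\le\log m$, the fields $b^\delta$ are bounded in $L^2$ and the positive parts of the sink rates $\nu^\delta$ are bounded in $L^1$. Integrating \eqref{eq:nu} shows that $\nu^\delta$ itself is bounded in $L^1$.

\emph{Step 2: restoring the mass when $d=2$.} Smoothing may lose a little mass at all times, and this would trigger the last term of the cost. We put the lost mass into a narrow smooth peak. The parameters are chosen in the order $\lambda$ large, $M$ large, $\delta$ small.

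Let $\Theta$ be smooth, concave and nondecreasing, with $\Theta(z)=z$ for $z\le M$, constant for $z\ge M+1$, and $|\Theta''|\le C$. Put $\rho_1=\exp\Theta(s^\delta)$ and $b_1=\Theta'(s^\delta)b^\delta$. By \eqref{eq:nu}, the sink rate of this pair is
\[
 \nu_1=\Theta'\nu^\delta+(\Theta''+\Theta'^2-\Theta')\bigl(|\nabla s^\delta|^2-b^\delta\cdot\nabla s^\delta\bigr).
\]
The second term is supported on $\{s^\delta>M\}$, a set of measure at most $Tm\e^{-M}$. The families $|\nabla s^\delta|^2$ and $\rho^\delta$ are uniformly integrable. The initial term of $\mathcal C$ grows by at most $m\e^{-M}$. Hence, as $M\to\infty$ and uniformly in $\delta$,
\[
 \mathcal C(\rho_1,b_1)\le\mathcal C(\rho^\delta,b^\delta)+o(1),\qquad\|\rho_1-\rho^\delta\|_{L^1}\to0 .
\]
The mass $\mu(t)=\int\rho_1\le m$ satisfies $\mu'=-\int\nu_1\rho_1$. So its total variation is at most $C\e^M$.

Put $\eta=\e^{-\lambda M^2}$. By Trudinger's theorem \cite{Tru}, every $f\in H^1(\T^2)$ satisfies $\int\e^{\lambda'f^2}<\infty$ for all $\lambda'$. For almost every $t$, therefore, $\int\rho_t\1_{\{s_t>M\}}\le\eta/2$ once $M$ is large. As $\delta\to0$, $\mu$ converges in measure to $\int\exp\Theta(s_t)$. So for $M$ large and $\delta$ small we have $\mu\ge m-\eta$ on $\{t:\int\rho_t=m\}$, up to a set of arbitrarily small measure.

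Let $p$ be smooth with values in $[\e^{-2M},\e^{2M}]$. We ask that $p=\e^{2M}$ on a disc $D$ of radius $\eta^{1/2}$, and that $p=\e^{-2M}$ outside the concentric disc of radius $\eta^{1/4}$. Interpolating $\log p$ as a function of the logarithm of the radius, we achieve
\[
 \int|\nabla\log p|^2\le\frac{CM^2}{\log(1/\eta)}=\frac C\lambda .
\]
Note that $\int p\to0$ as $M\to\infty$. Let $\psi\ge0$ be smooth and supported in $D$, with $\int\psi=1$ and $|\nabla\psi|\le C\eta^{-3/2}$. Let $\Gamma$ be smooth, with $\Gamma(z)=z$ for $z\le\eta$, $0\le\Gamma'\le1$ and $\Gamma\le2\eta$. Define
\[
 \rho_2=p+\Gamma\bigl(m-\mu(t)\bigr)\psi,\qquad b_2=\nabla\log\rho_2 .
\]
The sink rate of this pair is $\nu_2=-\partial_t\rho_2/\rho_2$. Since $\rho_2\ge\e^{2M}$ on $D$,
\[
 \iint|b_2|^2\le C/\lambda+C\e^{-4M},\qquad\iint|\nu_2|\le C\e^{-M}.
\]

Finally put $\hat\rho=\rho_1+\rho_2$, $\hat b=(\rho_1b_1+\rho_2b_2)/\hat\rho$ and $\hat m=m+\int p$. The drift and the sink rate of $\hat\rho$ are pointwise convex combinations of those of $\rho_1$ and $\rho_2$. Also $\hat\rho\ge\rho_1$. Hence
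\[
 \mathcal C(\hat\rho,\hat b)\le\mathcal C(\rho_1,b_1)+C/\lambda+C\e^{-M}.
\]
Moreover $\int\hat\rho_t\le\hat m$, with equality whenever $\mu(t)\ge m-\eta$.

For $d\ge3$ we simply take $(\hat\rho,\hat b,\hat m)=(\rho^\delta,b^\delta,m)$. In both cases $(\hat\rho,\hat m)$ is arbitrarily close to $(\rho,m)$, and $\mathcal C(\hat\rho,\hat b)\le\mathcal J(\rho)+o(1)$. For $d=2$ we also have
\[
 \bigl|\{t:\textstyle\int\hat\rho_t<\hat m\}\bigr|\le\bigl|\{t:\int\rho_t<m\}\bigr|+o(1).
\]

\emph{Step 3: time discretization.} Take a grid $(t_k)$ of mesh $\tau$. On each interval solve \eqref{eq:FP} with drift $\hat b$, starting from $\hat\rho_{t_k}$. At the end of a full interval the solution is $\hat\rho_{t_{k+1}}(1+\tau\hat\nu_{t_k}+O(\tau^2))$, where $\hat\nu$ is the sink rate of $(\hat\rho,\hat b)$. So the jump terms in the cost sum to $\iint\hat\nu_++O(\tau)$. For a suitable offset of the grid, the intervals with $\sigma_k>0$ have total length at most $|\{t:\int\hat\rho_t<\hat m\}|+O(\tau)$.

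Write $\pi_t-\rho_t=(m-\int\rho_t)\,q_t$ with probability measures $q_t$. Choose the points $x_k$ independently, with law the average of $q_t$ over $[t_k,t_{k+1}]$. By the law of large numbers, as $\tau\to0$ the path of the protocol converges in probability to $\hat\rho_t+(\hat m-\int\hat\rho_t)q_t$. This is arbitrarily close to $\pi$. The proof of Theorem~\ref{thm:main} is complete.
\end{proof}

\subsection{Small and large fluctuations. Proof of Corollary~\ref{cor:mft}}\label{sec:cor}

\begin{proof}
(a) For the inequality take $\rho=\pi$ in \eqref{eq:I} and use Proposition~\ref{prop:smooth}. For the equality let $p$ be the solution with spatial mean zero of
\[
 2\dv(\pi^2\nabla p)=\Delta\pi-\partial_t\pi .
\]
Then $\pi$ solves \eqref{eq:FP} with $b=2\pi\nabla p$. Put
\[
 \varphi=\pi\Bigl(\frac{2-t/T}{3m}-p\Bigr),\qquad\xi=\nabla\log\pi .
\]
If $\pi$ is close to a constant, then $0<\varphi<1$ and the coefficient of $s$ in \eqref{eq:L} is negative.

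Turn $\varphi$ into a test function $\varphi^\delta$ by a monotone interpolation in time, with $1$ on $[0,\delta]$ and with $0$ on $[T-\delta,T]$. On these two intervals the coefficient of $s$ is bounded above, uniformly in $\delta$. So every $\rho\le\pi$ with $\mathcal J(\rho)<\infty$ satisfies
\[
 \mathcal J(\rho)\ge\mathcal L(\log\rho;\varphi^\delta,\xi)\ge\mathcal L(\log\pi;\varphi^\delta,\xi)-O(\delta).
\]
As $\delta\to0$, the right side tends to \eqref{eq:ibp} with $s=\log\pi$. There $\nabla\varphi-\varphi\nabla s=-\pi\nabla p$ and $\int\varphi\nu^0=2\int\pi^2|\nabla p|^2$. The limit is thus $-\int\log\pi_0+\frac14\iint|b|^2$, and $I(\pi)\ge I_{\mathrm{MFT}}(\pi)$.

(b) Take $\rho=a$ and $b=0$. For the oscillating profile, multiply \eqref{eq:FP} by $\pi$ and integrate. This gives $\|b\|_{L^2}\ge\frac12\|\nabla\pi\|_{L^2}$, which tends to infinity with $n$.

(c) The functional $\mathcal J$ is convex in $\log\rho$, and a weighted geometric mean is at most the corresponding arithmetic mean.
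\end{proof}

\appendix

\section{Two inequalities on the planar lattice}\label{app:lattice}

Part (a) below is a discrete Trudinger inequality that tolerates a bounded number of broken edges. Part (b) is the origin of the factor four.

\begin{lemma}\label{lem:lattice}
Let $d=2$ and $B,R\ge1$. Let $u:\Lambda\to[0,\log(2N)]$ satisfy $\la u\ra\le1$ and $\sum_e\min((\nabla_eu)^2,1)\le B$.
\begin{enumerate}[(a)]
\item We have $\sum_i(\e^{u_i}-1)\le C_B(\sum_iu_i+N)$.
\item If $\max u\ge\log(N/4)$ and $N\ge N_0(B,R)$, then at least four edges have $|\nabla_eu|\ge R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $a_j=\#\{u>j\}$, so that $a_2\le\frac12\sum_iu_i\le N^2/2$. A set of $a\le N^2/2$ sites has at least $\sqrt a$ boundary edges \cite{BL}. Let $E_j$ be the set of edges with $|\nabla_eu|\le1$ that lie in the boundary of $\{u>z\}$ for some $z\in(j,j+1)$. Put $\mathcal E_j=\sum_{e\in E_j}(\nabla_eu)^2$. Then $\#E_j\le4a_j$ and $\sum_j\mathcal E_j\le2B$.

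Let $j\ge2$ and $a_{j+1}\ge4B^2$. At most $B$ edges have $|\nabla_eu|>1$. So each of the above boundaries contains at least $\frac12\sqrt{a_{j+1}}$ edges of $E_j$. Integration over $z$ gives
\[
 \tfrac12\sqrt{a_{j+1}}\le\sum_{e\in E_j}|\nabla_eu|\le\sqrt{4a_j\mathcal E_j}.
\]
By the inequality of arithmetic and geometric means,
\[
 a_{2+n}\le\max\bigl(4B^2,\ a_2(32B/n)^n\bigr)\qquad(n\ge1).
\]
Hence $\sum_{u_i>2}\e^{u_i}\le\sum_{0\le n\le\log(2N)}\e^{n+3}a_{2+n}\le C_B(a_2+N)$. For $u_i\le2$ we use $\e^{u_i}-1\le4u_i$.

(b) Two adjacent sites are joined by four edge-disjoint paths, of lengths $1$, $3$, $3$ and $9$. Suppose that at most three edges have $|\nabla_eu|\ge R$. Then one of the four paths avoids them, so every edge has $|\nabla_eu|\le9R$. Hence $\sum_e(\nabla_eu)^2\le81R^2B$. Effective resistances in $\Lambda$ are $O(\log N)$, and therefore $\max u-\min u\le CR\sqrt{B\log N}$. Since $\min u\le1$, this contradicts the assumption for large $N$.
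\end{proof}

\begin{thebibliography}{99}

\bibitem{MFT} L.~Bertini, A.~De~Sole, D.~Gabrielli, G.~Jona-Lasinio, and C.~Landim, \emph{Macroscopic fluctuation theory}, Rev. Mod. Phys. \textbf{87} (2015), 593--636.

\bibitem{BGL} L.~Bertini, D.~Gabrielli, and J.L. Lebowitz, \emph{Large deviations for a stochastic model of heat flow}, J. Stat. Phys. \textbf{121} (2005), 843--885.

\bibitem{BL} B.~Bollob\'as and I.~Leader, \emph{Edge-isoperimetric inequalities in the grid}, Combinatorica \textbf{11} (1991), 299--314.

\bibitem{BC} J.K. Brooks and R.V. Chacon, \emph{Continuity and compactness of measures}, Adv. Math. \textbf{37} (1980), 16--26.

\bibitem{CGGR} G.~Carinci, C.~Giardin\`a, C.~Giberti, and F.~Redig, \emph{Duality for stochastic models of transport}, J. Stat. Phys. \textbf{152} (2013), 657--697.

\bibitem{DFG} A.~De~Masi, P.A. Ferrari, and D.~Gabrielli, \emph{Hidden temperature in the KMP model}, arXiv:2310.01672, 2023.

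\bibitem{DZ} A.~Dembo and O.~Zeitouni, \emph{Large deviations techniques and applications}, second ed., Springer, New York, 1998.

\bibitem{DV} M.D. Donsker and S.R.S. Varadhan, \emph{Large deviations from a hydrodynamic scaling limit}, Comm. Pure Appl. Math. \textbf{42} (1989), 243--270.

\bibitem{FG} B.~Fehrman and B.~Gess, \emph{Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift}, Invent. Math. \textbf{234} (2023), 573--636.

\bibitem{FN} E.~Feireisl and A.~Novotn\'y, \emph{Singular limits in thermodynamics of viscous fluids}, Birkh\"auser, Basel, 2009.

\bibitem{FJW} S.~Floreani, S.~Jansen, and S.~Wagner, \emph{Representations of the $su(1,1)$ current algebra and probabilistic perspectives}, arXiv:2402.07493, 2024.

\bibitem{GKRV} C.~Giardin\`a, J.~Kurchan, F.~Redig, and K.~Vafayi, \emph{Duality and hidden symmetries in interacting particle systems}, J. Stat. Phys. \textbf{135} (2009), 25--55.

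\bibitem{GRT} C.~Giardin\`a, F.~Redig, and B.~van Tol, \emph{Intertwining and propagation of mixtures for generalized KMP models and harmonic models}, arXiv:2406.01160, 2024.

\bibitem{GS} C.~Giardin\`a and T.~Sasamoto, \emph{Path space large deviation on a lattice for interacting particle systems}, arXiv:2610.33524, 2026.

\bibitem{Hey} D.~Heydecker, \emph{Pathological large deviations of the KMP process in dimension $d\ge2$}, arXiv:2605.26652, 2026.

\bibitem{KMP} C.~Kipnis, C.~Marchioro, and E.~Presutti, \emph{Heat flow in an exactly solvable model}, J. Stat. Phys. \textbf{27} (1982), 65--74.

\bibitem{KOV} C.~Kipnis, S.~Olla, and S.R.S. Varadhan, \emph{Hydrodynamics and large deviation for simple exclusion processes}, Comm. Pure Appl. Math. \textbf{42} (1989), 115--137.

\bibitem{Sion} M.~Sion, \emph{On general minimax theorems}, Pacific J. Math. \textbf{8} (1958), 171--176.

\bibitem{Tru} N.S. Trudinger, \emph{On imbeddings into Orlicz spaces and some applications}, J. Math. Mech. \textbf{17} (1967), 473--483.

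\bibitem{Var} S.R.S. Varadhan, \emph{Large deviations for the asymmetric simple exclusion process}, Stochastic analysis on large scale interacting systems, Adv. Stud. Pure Math., vol.~39, Math. Soc. Japan, Tokyo, 2004, pp.~1--27.

\end{thebibliography}

\end{document}
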